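\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{main}{Main~Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\mbar}{{\overline{M}}}
\newcommand{\so}{{\mathcal{O}}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Riemann--Roch inequalities on $\mbar_{g,n}$]
{Riemann--Roch inequalities for line bundles on $\mbar_{g,n}$ in large genus}
\author{Claude}
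\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
The number of sections of any line bundle $D$ on $\mbar_{g,n}$ is bounded
below by the normalized volume of $D-K$ and above by that of $D$, up to a
perturbation of these classes which is independent of $D$ and $n$ and tends to
zero as $g\to\infty$. For tautological line bundles the bounds are Hodge
integrals. It follows that for large $g$ the bicanonical map of $\mbar_g$ is
birational, and that Teichm\"uller modular forms of weight $14$ give a
birational map and can vanish along the boundary to an order comparable to
$(\log g)^2$.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{L}, Y.-P.~Lee pursued a $K$-theoretic counterpart of
Witten--Kontsevich theory, in which intersection numbers on $\mbar_{g,n}$ give
way to Euler characteristics of the line bundles
\begin{equation}\label{e:taut}
 \h^{a}\otimes L_1^{d_1}\otimes\cdots\otimes L_n^{d_n}.
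\end{equation}
The $L_i$ are the cotangent lines at the marked points and $\h$ is the
determinant of the Hodge bundle. In genus zero, for $d_i\ge0$, these Euler
characteristics count sections, by Pandharipande's vanishing theorem \cite{P}.
Lee's algorithm in genus one starts from the dimensions of spaces of modular
forms. In higher genus Kawasaki's formula still reaches the Euler
characteristics \cite{G}, but they need not count sections. This article is
about the sections themselves, for all line bundles.

Write $N=3g-3+n$, $\lambda=c_1(\h)$, $\psi_i=c_1(L_i)$ and $\psi=\sum\psi_i$.
Let $\delta$ be the boundary, $K=13\lambda-2\delta+\psi$ the canonical class of
the stack, and $\kappa=12\lambda-\delta+\psi$, which is ample \cite{C}. For a
rational divisor class $G$ put
\[
 V(G)=\limsup_{m\to\infty} h^0(mG)/m^N .
\]
This is positive exactly when $G$ is big, and equals $\int\exp G$ when $G$ is
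nef. We prove that for each $\eps>0$, once $g$ is large, \emph{every} line
bundle $D$ on \emph{every} $\mbar_{g,n}$ satisfies
\begin{equation}\label{e:main}
 V\bigl(D-K-\eps(\lambda+\psi)\bigr)\ \le\ h^0(\mbar_{g,n},D)\ \le\
 V\bigl(D+\eps(\lambda+\psi)\bigr),
\end{equation}
and that $|D|$ is birational whenever the left side is positive.

The point is that no multiple of $D$ is taken. The theorem of Harris and
Mumford on the Kodaira dimension \cite{HM} concerns high multiples of a class.
So does the slope of $\mbar_g$, which Bakker and Grushevsky \cite{BG} have
shown to be of order $(\log g)^{-2}$. General theorems that descend to a fixed
line bundle have constants growing with the dimension. For instance $|K+mG|$ is
birational for nef and big $G$ if $m\ge2N^2$ \cite{EKL}, and the bound for
pluricanonical maps in \cite{HMc} also depends on $N$. We know of no earlier
bound for the pluricanonical maps of $\mbar_g$ that is independent of $g$.
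Our theorem, together with \cite{BG}, shows that the second one is birational
for large $g$, and that the order of magnitude of the slope is already attained
in weight $14$ (Corollary~\ref{c:2}). For the bundles \eqref{e:taut} it bounds
the number of sections by Hodge integrals (Corollary~\ref{c:1}).

The proof constructs a valuation for which the Newton--Okounkov body of a small
multiple of $\lambda+\psi$ contains a fundamental domain of the lattice. The
valuation comes from a degeneration in three steps.

\textbf{First step:} Pinch the curve into two halves meeting at two points.
Theta functions evaluated at multiples of points of small height give modular
forms of small weight with large, explicit leading terms
(Proposition~\ref{p:first}).

\textbf{Second step:} Bisect each half repeatedly, until it is a chain of
curves of bounded genus. The weights spent are bounded by a geometric series
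(Proposition~\ref{p:second}).

\textbf{Third step:} (initial data) On each link $(C,x,y)$ of the resulting
necklace, the first step has left theta functions at a large multiple of $x-y$.
They supply as much positivity as is needed (Proposition~\ref{p:third}).

Section~2 sets up the language. The second and third steps come next, and the
first step last, followed by the Main Theorem. The Appendix passes from convex
bodies to sections by a vanishing theorem.

\section{Generalities on valuations}
We work over $\cc$. A \emph{divisor} on a variety $X$ means a $\qq$-Cartier
$\qq$-divisor on some normal projective model of $X$, identified with its
pullbacks to higher models. All coefficients, including $\eps$, are rational.
Our moduli stacks have trivial generic stabilizers, and their line bundles are
regarded as divisors on the coarse spaces. We write $G\le G'$ if $G'-G$ is
pseudo-effective.

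A \emph{flag} of length $r$ on $X$ is a surjective valuation
$\nu:\cc(X)^*\to\zz^r$ (lexicographic order), trivial on $\cc$, whose residue
field has transcendence degree $\dim X-r$. It is \emph{full} if $r=\dim X$. The
flags of length one are the valuations $\ord_E$, for prime divisors $E$ on
models of $X$. Let $\mu$ be a flag with residue field $\cc(Y)$ and $\nu'$ a flag
on $Y$. Choose functions $z_i$ whose values under $\mu$ are the standard basis.
The \emph{composite} flag is
\[
 f\mapsto\bigl(\mu(f),\ \nu'((fz^{-\mu(f)})|_Y)\bigr).
\]
Every flag is a composite of flags of length one. On a sufficiently high model
the center of $\mu$ is birational to $Y$. Restriction to it takes a nef divisor
$H$ on $X$ to a nef class $H|_\mu$ on $Y$.

For a divisor $G$ put
\[
 \Sigma(G)=\{F\in\cc(X)^*\otimes\qq:\ \dv F+G\text{ is effective}\},\qquad
 \Delta_\nu(G)=\overline{\nu(\Sigma(G))}\subset\rr^r .
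\]
The set $\Delta_\nu(G)$ is compact and convex, and linear equivalence changes
it by a translation. It is homogeneous in $G$, and
$\Delta_\nu(G)+\Delta_\nu(G')\subset\Delta_\nu(G+G')$.

\begin{theorem*}{\rm\cite{KK,LM,B}}
If $\nu$ is full, it takes exactly $m$ values on an $m$-dimensional space of
functions. For big $G$ the Euclidean volume of $\Delta_\nu(G)$ is
$\limsup h^0(mG)/m^{\dim X}$.
\end{theorem*}

A subset of $\rr^r$ \emph{covers} if its translates by $\zz^r$ fill $\rr^r$. We
call $G$ \emph{wide} for $\nu$ if $\Delta_\nu(G+B)$ covers for every big divisor
$B$. If $G$ is wide and $G\le G'$, then $G'$ is wide.

\begin{proposition}\label{p:rules}
\textup{(a)} If $G_i$ is wide for $\nu_i$ on $X_i$, $i=1,2$, then
$G_1\boxplus G_2$ is wide for the product flag on $X_1\times X_2$.

\textup{(b)} If $G$ is wide for $\mu$, $H$ is nef, and $H|_\mu$ is wide for
$\nu'$, then $G+H$ is wide for the composite $\nu$ of $\mu$ and $\nu'$.

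\textup{(c)} If $H$ is nef on a smooth projective $X$ of dimension $d$, with
Seshadri constant at least $d$ at $x$, then $H$ is wide for a full flag
centered at $x$.
\end{proposition}

\begin{proof}
(a) A big divisor on the product is equivalent to $B_1\boxplus B_2$ plus an
effective divisor, with $B_i$ big. So the body in question contains a translate
of $\Delta_{\nu_1}(G_1+B_1)\times\Delta_{\nu_2}(G_2+B_2)$.

(b) On a high model write $B=B'+A$, with $B'$ big and $A$ ample, and let $Y$ be
the center of $\mu$. Represent the ample class $H+A$ by a divisor whose support
does not contain $Y$. Some multiple of $(H+A)|_Y$ has a nonzero section $s_0$
in the conductor of $Y$. If $s$ is a section of a multiple of $H+A$ on the
normalization of $Y$, then $s_0s^m$ is a section on $Y$, and it extends to the
model for large $m$ by Serre vanishing. Letting $m\to\infty$ gives
\[
 \Delta_\nu(H+A)\supset\{0\}\times\Delta_{\nu'}(H|_\mu+A|_Y),
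\]
and the last factor covers. Also $\Delta_\nu(G+B')$ projects onto
$\Delta_\mu(G+B')$, which covers. Hence the sum of the two bodies covers.

(c) Take the leading exponent of the Taylor series at $x$ in the graded
lexicographic order. After a unimodular change of coordinates this is a full
flag. For ample $A$ and large divisible $m$, the sections of $m(H+A)$ generate
$md$-jets at $x$. So the body of $H+A$ contains a unit cube. Given $B$, choose
$A$ with $B-A$ big.
\end{proof}

The following statement, proved in the Appendix, reduces our task to wideness.

\begin{proposition}\label{p:reduce}
Let $g\ge4$ and $0<\eps\le1$. Suppose that $\frac{\eps^2}{34}(\lambda+\psi)$ is
wide for a full flag on $\mbar_{g,n}$. Then \eqref{e:main} holds for every line
bundle $D$, and $|D|$ is birational if $D-K-\eps(\lambda+\psi)$ is big.
\end{proposition}

We use freely that $\lambda$ is semiample, and big on $\mbar_g$; that $\psi_i$
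is nef and big; and that gluing maps pull $\lambda$ and $\kappa$ back to the
sums of the same classes on the factors.

\section{Degeneration scheme: second step}
A \emph{chain} in $\mbar_{h,2}$ is obtained from smooth curves
$(C^i,x^i,y^i)$ by gluing $y^i$ to $x^{i+1}$. The marked points are the two
free ends.

\begin{proposition}\label{p:second}
Let $h\ge\gamma\ge2$. There is a flag on $\mbar_{h,2}$ for which
$\frac{20}{\gamma}\lambda$ is wide, whose center is a stratum of chains with
genera $\gamma\le\gamma_i<2\gamma$, and whose residue field is the function
field of $\prod_i\mbar_{\gamma_i,2}$.
\end{proposition}

\begin{proof}
We prove by induction on $h$ that the smaller coefficient
$w(h)=\frac{20}{\gamma}-\frac{10}{h-1}\ge0$ suffices. For $h<2\gamma$ take the
flag of length zero.

Otherwise put $h'=\lfloor h/2\rfloor$ and $h''=h-h'$, and let $E$ be the divisor
of chains with genera $h',h''$. It is birational to
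$\mbar_{h',2}\times\mbar_{h'',2}$. Moriwaki \cite{Mo} proved that
\[
 (8h+4)\lambda-h\delta_0-\sum_{i\ge1}4i(h-i)\delta_i
\]
is pseudo-effective on $\mbar_h$. For $h\ge4$ we have $(2h+1)/(h'h'')<10/h$, so
$\frac{10}{h}\lambda-\delta_{h'}$ is big. Thus on $\mbar_{h,2}$ the class
$\frac{10}{h}\lambda$ has an effective representative of multiplicity at least
one along $E$. Being semiample, it also has one of multiplicity zero. It is
therefore wide for $\ord_E$.

Since $h''-1\le(h-1)/2$, we have $w(h')\le w(h'')\le w(h)-10/h$. Apply
Proposition~\ref{p:rules}(a),(b) with $G=\frac{10}h\lambda$ and
$H=w(h'')\lambda$.
\end{proof}

\section{Degeneration scheme: third step}
Put $\e(x)=\exp(2\pi ix)$. The theta functions of second order in genus $h$ are
\[
 \vartheta_a(z,\tau)=\sum_{m\in\zz^h+a}\e(m^t\tau m+2m^tz),\qquad
 a\in\tfrac12\zz^h/\zz^h .
\]
We recall their classical properties \cite{I}. They have no common zero. They
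have a common factor of automorphy under the period lattice. An element of
$\mathrm{Sp}(2h,\zz)$ with lower blocks $c,d$ multiplies the vector
$(\vartheta_a)$ by
\begin{equation}\label{e:aut}
 \det(c\tau+d)^{1/2}\,\e\bigl(z^t(c\tau+d)^{-1}cz\bigr)
\end{equation}
and by a matrix in a finite group $G_h$.

Let $Q_h=\pp^{2^h-1}/G_h$, and let $\so(1)$ be the rational class on $Q_h$ which
pulls back to the hyperplane class. A point $z$ of a principally polarized
abelian variety $J$ determines a point $\Phi(J,z)\in Q_h$, algebraically in
families. For a product $J_1\times J_2$, this point is the image of
$(\Phi(J_1,z_1),\Phi(J_2,z_2))$ under the Segre map. Let $T_j$ be the nef
divisor on a model of $\mbar_{h,2}$ obtained by pulling back $\so(1)$ along
\[
 (C,x,y)\mapsto\Phi\bigl(JC,\,j(x-y)\bigr).
\]

\begin{proposition}\label{p:third}
Fix $h\ge2$ and $\eta>0$. For all large $j$, and any very general point of
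$\mbar_{h,2}$, the divisor $\eta(\kappa+T_j)$ is wide for a full flag centered
at that point.
\end{proposition}

\begin{proof}
Fix a smooth pointed curve $o=(C,x,y)$ without automorphisms, with $JC$ simple
and $x-y$ not torsion. Let $X_j$ be a smooth model carrying $T_j$ and
isomorphic to $\mbar_{h,2}$ over a small fixed ball $U$ around $o$.
Subvarieties through $o$ are identified with their strict transforms.

\textbf{Curves:} We claim that, for each $R$, the degree $T_j\cdot B$ tends to
infinity uniformly over irreducible curves $B\ni o$ with $\kappa\cdot B\le R$.

On $U$ choose a period matrix $\tau$ and a lift $z$ of $x-y$. Put
\[
 u=4\pi\,(\im z)^t(\im\tau)^{-1}\im z,\qquad
 u_j=j^{-2}\log\sum_a|\vartheta_a(jz,\tau)|^2 .
\]
As a function of $(z,\tau)$, the difference $u_1-u$ is continuous and periodic
in $z$. Hence $u_j\to u$ uniformly on compact subsets of $U$. Moreover
$T_j\cdot B\ge j^2\int_{B\cap U}dd^cu_j$.

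If the claim fails, there are $j_i\to\infty$ and curves $B_i\ni o$ of bounded
degree with $\int_{B_i\cap U}dd^cu_{j_i}\to0$. A subsequence of the $B_i$
converges to an effective cycle, which has a component $B\ni o$. By the uniform
convergence of the potentials, the semipositive form $dd^cu$ vanishes on
$B\cap U$.

Write $z=b_1+\tau b_2$ with $b=(b_1,b_2)\in\rr^{2h}$. Up to a positive constant,
$dd^cu$ is the Hermitian form $(\im\tau)^{-1}$ evaluated on $db_1+\tau\,db_2$.
So $b$ is constant on a branch of $B$, and stays constant under analytic
continuation along $B\cap M_{h,2}$. We conclude as in Manin's theorem of the
kernel (compare \cite{CMZ}). Each monodromy matrix $\phi$ of this family
satisfies $(\phi-1)b\in\zz^{2h}$. So $b$ is the sum of a rational vector and an
invariant vector, and the latter is nonzero because $x-y$ is not torsion at
$o$. By the theorem of the fixed part \cite[\S4.1]{D}, the invariants form a
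constant Hodge substructure. As $JC$ is simple, it is the whole Hodge
structure. Thus $\tau$ and $z$ are constant. By Torelli's theorem, and because
$(x,y)\mapsto x-y$ has finite fibers off the diagonal, $B$ is a point. This
contradiction proves the claim.

\textbf{Subvarieties:} Let $Z\ni o$ be a subvariety of dimension $r\ge1$. Then
\[
 (\kappa+T_j)^r\cdot Z\ \ge\ \kappa^r\cdot Z+T_j\cdot\kappa^{r-1}\cdot Z .
\]
Fix $m$ with $m\kappa$ very ample on the coarse space. Cutting $Z$ by $r-1$
general members of $|m\kappa|$ through $o$, we find a curve $B\ni o$ with
\[
 \kappa\cdot B\le m^{r-1}\kappa^r\cdot Z,\qquad
 T_j\cdot B\le m^{r-1}T_j\cdot\kappa^{r-1}\cdot Z.
\]
By the claim, $(\kappa+T_j)^r\cdot Z\to\infty$ uniformly in $Z\ni o$.

Let $\mathcal B_j$ be the union of the loci swept out by those components of the
Chow variety which do not sweep out all of $X_j$. It is a countable union of
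proper subvarieties. A subvariety not contained in $\mathcal B_j$ is numerically
equivalent to an effective cycle through $o$. Since $\kappa+T_j$ is nef, such a
subvariety obeys the same lower bound.

Now we use \cite[Theorem~3.1]{EKL}: if $H$ is nef and
$H^r\cdot Z\ge(r\alpha)^r$ for all $r\ge1$ and all $r$-dimensional subvarieties
$Z$ not contained in a given countable union of proper subvarieties, then $H$
has Seshadri constant at least $\alpha$ at a very general point. So the Seshadri
constant of $\kappa+T_j$ at a very general point tends to infinity, and
Proposition~\ref{p:rules}(c) applies.
\end{proof}

\section{Degeneration scheme: first step}
Fix integers $\gamma,k\ge2$. Write $g-1=h_1+h_2$ with $h_2-h_1\in\{1,2\}$.
Consider the curves obtained from $(C_1,x_1,x_2)\in M_{h_1,2}$ and
$(C_2,y_1,y_2)\in M_{h_2,2}$ by gluing $x_i$ to $y_i$, and let $t_i$ be a
smoothing parameter of the $i$-th node. Expand a function in $t_1,t_2$ at the
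general such curve. Let $\mu$ assign to it the exponent $(a,b)$ of the leading
monomial $t_1^at_2^b$, for the lexicographic order on $(a+kb,b)$.

Up to this unimodular change of coordinates, $\mu$ is a flag of length two on
$\mbar_g$ with residue field $k_0=\cc(\mbar_{h_1,2}\times\mbar_{h_2,2})$.
Indeed, the completed local ring of the stratum is the ring of invariants in
$k_0[[t_1,t_2]]$ of the involution exchanging the nodes. It contains $t_1t_2$,
and for each $f\in k_0^*$ the trace of $ft_1$, whose leading term is $ft_1$.

Let $\mu'$ be the composite of $\mu$ with the product of the flags of
Proposition~\ref{p:second} for $h_1$ and $h_2$. Its center consists of
\emph{necklaces}, that is, closed chains, with links of genera
$\gamma\le\gamma_i<2\gamma$. Its residue field is the function field of
$Y=\prod_i\mbar_{\gamma_i,2}$.

\begin{proposition}\label{p:first}
Fix also $j\ge1$. For all large $g$ the following hold.

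\textup{(a)} The body $\Delta_\mu(\lambda)$ contains a parallelogram with sides
$\frac1{24}(1,1)$ and $\frac{j^2}{6}(k^2,1)$.

\textup{(b)} There is a nef divisor $S\le\lambda$ on a model of $\mbar_g$ such
that $S|_{\mu'}\ge\frac16\boxplus_iT_{j_i}$ on $Y$, for some
$j_i\in\{j,kj\}$.
\end{proposition}

\begin{remark}
The behavior at curves with two nodes that is used here is a height jump, of the
kind found by Hain \cite{H} for the Moriwaki divisor; see also \cite{BHJ}. We
compute it directly. A necklace is needed because the theta functions would
contribute little to the last link of an open chain.
\end{remark}

\begin{proof}
\textbf{Construction:} Put $M=(k+1)j$. For points $p,q$ of a smooth curve $C$
let $z=\int_q^p(\omega_1,\dots,\omega_g)$, the $\omega_i$ being normalized
holomorphic differentials. The prime form \cite[Chapter~II]{F} is given by
\begin{equation}\label{e:prime}
 \mathsf E(p,q)^2=\frac{\theta[\beta](z,\tau)^2}{\zeta(p)\zeta(q)},\qquad
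 \zeta=\sum_i\partial_i\theta[\beta](0,\tau)\,\omega_i ,
\end{equation}
for any nonsingular odd characteristic $\beta$. It vanishes only on the
diagonal, and simply there. Consider the vector
\[
 \sigma(p,q)=\bigl(\vartheta_a(Mz,\tau)\,\mathsf E(p,q)^{-2M^2}\bigr)_a .
\]
The exponential factors of automorphy cancel, both for the period lattice and
in \eqref{e:aut}. So, up to the action of $G_g$, the entries of $\sigma$ are
holomorphic sections of
\[
 \tfrac12\lambda+M^2(\omega_p+\omega_q+2\,\mathrm{Diag})
\]
on the square of the universal curve over $M_g$. Here $\omega_p,\omega_q$ are
the two pullbacks of the relative dualizing class $\omega$.

On the universal curve $\pi:\mbar_{g,1}\to\mbar_g$ the class
$A=\omega+\pi^*\kappa/(2g-2)$ is ample, because $\omega+\pi^*\kappa$ is ample
and $\omega$ is nef. Take general members $Z_1,Z_2$ of a very ample multiple
$|mA|$. They have degree $c=m(2g-2)$ over $\mbar_g$. On the general curves in
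the centers of $\mu$ and $\mu'$ they cut out disjoint sets of distinct smooth
points. Each $Z_i$ has $2mh$ points on a component of genus $h$. Define a
rational map
\[
 \Psi:\mbar_g\dashrightarrow\Sym^{c^2}Q_g,\qquad
 C\mapsto\sum_{p\in Z_1\cap C,\ q\in Z_2\cap C}\bigl[\Phi(JC,M(p-q))\bigr].
\]
Let $\so(1)$ on the symmetric product be the class descended from
$\so(1,\dots,1)$, and put $S=c^{-2}\Psi^*\so(1)$.

\textbf{Weight:} For divisible $\ell$, a section of $\so(\ell)$ is a symmetric
polynomial $P$ in $c^2$ vectors, invariant under $G_g$ and of degree $\ell$ in
each. Substituting the vectors $\sigma(p,q)$ gives a section $f_P$, holomorphic
on $M_g$, of a norm line bundle. This bundle is defined off a subset of
codimension two, and so extends to $\mbar_g$. From
$\pi_*(\omega\cdot Z_i)=2m\kappa$ and $\pi_*(Z_1\cdot Z_2)=3m^2\kappa$, its
class is
\[
 \ell c^2\bigl(\tfrac12\lambda+\rho\kappa\bigr),\qquad
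 \rho=M^2\Bigl(\frac4{2g-2}+\frac6{(2g-2)^2}\Bigr).
\]
Assume that $g$ is so large that $\rho\le1/24$, and put $w=\frac12+12\rho\le1$.
Multiplying $f_P$ by the equation of $\ell c^2\rho\,\delta$ gives a section
$F_P$ of $\ell c^2w\lambda$ on $M_g$. It is holomorphic on $\mbar_g$, since the
boundary of the normalized Satake compactification has codimension two. The
$F_P$ define $\Psi$, so $S\le w\lambda\le\lambda$.

\textbf{Leading terms:} Number the homology basis from $0$. Let $A_0$ be the
vanishing cycle, let $B_0$ run from $x_1$ to $x_2$ on $C_1$ and from $y_2$ to
$y_1$ on $C_2$, and take the other cycles on the components. Write
\[
 \tau=\begin{pmatrix}\tau_{00}&v^t\\ v&\tau'\end{pmatrix},\qquad z=(z_0,z').
\]
Let $\sim$ denote equality up to a unit near the general curve of the stratum.
By the standard degeneration formulas \cite[Chapter~III]{F},
$\e(\tau_{00})\sim t_1t_2$, while $\tau'$, $v$ and $z'$ are holomorphic. At
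$t_1=t_2=0$, the matrix $\tau'$ is a period matrix of $JC_1\times JC_2$, and $v$
represents $(x_2-x_1,\,y_1-y_2)$.

Suppose that $p$ tends to a point of $C_1$ and $q$ to a point of $C_2$, and
integrate through the first node. Then
\[
 \e(z_0)\sim t_1,\qquad z'\to(p-x_1,\,y_1-q),\qquad
 \mathsf E(p,q)^2\sim t_1^{-1}.
\]
For the last relation take in \eqref{e:prime} the characteristic equal to
$(\frac12,\frac12)$ in position $0$ and to zero elsewhere. For general $p,q$ the
numerator is then $\sim(t_1t_2)^{1/4}t_1^{-1}$ and the denominator is
$\sim(t_1t_2)^{1/4}$. Grouping the terms of $\vartheta_a$, $a=(a_0,a')$,
according to $m_0$, we get
\[
 \sigma_a(p,q)=\sum_{m_0\in\zz+a_0}(\text{unit})\cdot
 t_1^{(m_0+M)^2}\,t_2^{m_0^2}\ \vartheta_{a'}(Mz'+m_0v,\tau').
\]
The function $(m_0+M)^2+km_0^2$ has its only minimum at $m_0=-j$. So the leading
monomial of the vector $\sigma(p,q)$ is $t_1^{k^2j^2}t_2^{j^2}$. Its coefficient
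vanishes in the entries with $a_0=\frac12$, and in the others it is proportional
to the nonzero vector $(\vartheta_{a'}(\xi,\tau'))$, where
\begin{equation}\label{e:xi}
 \xi=\bigl(kj(p-x_1)+j(p-x_2),\ kj(y_1-q)+j(y_2-q)\bigr)\in JC_1\times JC_2 .
\end{equation}
The case with $p$ and $q$ exchanged is the same, as $\sigma$ is symmetric. If
$p$ and $q$ tend to the same component, then $\e(z_0)$ and $\mathsf E(p,q)$ are
units. The leading monomial is then $1$, and $\xi=M(p-q)$.

\textbf{Proof of (a):} The proportion of pairs $(p,q)$ on different components
is $\varphi=2h_1h_2/(g-1)^2$, which is at least $\frac13$ for large $g$. Choose
$P$ not vanishing at the leading coefficients. Then
\[
 \mu(F_P)=\ell c^2\bigl(\rho(1,1)+\varphi j^2(k^2,1)\bigr)
\]
in a local trivialization of $\lambda$. Since $(1-w)\lambda$ is semiample,
$\Delta_\mu(\lambda)$ contains $\rho(1,1)+\varphi j^2(k^2,1)$. Since $\lambda$
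and $12\lambda-\delta$ are semiample, it contains the segment from $0$ to
$\frac1{12}(1,1)$, and in particular $\rho(1,1)$. So it also contains a segment
with vector $\varphi j^2(k^2,1)$. The average of the two segments contains the
required parallelogram.

\textbf{Proof of (b):} We have shown that $\Psi$ specializes along $\mu$ to
\[
 \sum_{p,q}[\Phi(JC_1\times JC_2,\xi)],
\]
through the map $Q_{g-1}\to Q_g$ induced by the linear inclusion $a_0=0$. This
expression remains regular when $C_1$ and $C_2$ become general chains, since
chains are of compact type. The component of $\xi$ in the Jacobian of a link is
obtained by moving each point of the divisor to the nearest point of that link.

Fix a link $(C^i,x,y)$. Suppose that $p$ and $q$ lie on different halves and
that neither lies on $C^i$. By \eqref{e:xi}, the component of $\xi$ in $JC^i$ is
$\pm j(x-y)$ or $\pm kj(x-y)$. For large $g$ at least a third of all pairs are
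of this kind. So one of the multipliers $j,kj$, call it $j_i$, occurs for at
least a sixth of the pairs. Pass to a generically finite cover of $Y$ over which
all the points $p,q$ are rational. By the Segre formula, $S|_{\mu'}$ becomes
$c^{-2}$ times a sum of nef divisors, one for each pair and each link. At least
$c^2/6$ of those belonging to the $i$-th link equal $T_{j_i}$. Hence
$S|_{\mu'}-\frac16\boxplus_iT_{j_i}$ is nef on the cover, and so
pseudo-effective on $Y$.
\end{proof}

We can now put the three steps together.

\begin{main}
For every $\eps>0$ there is $g_0$ with the following property. If $g\ge g_0$,
$n\ge0$ and $D$ is a line bundle on $\mbar_{g,n}$, then
\[
 V\bigl(D-K-\eps(\lambda+\psi)\bigr)\le h^0(\mbar_{g,n},D)\le
 V\bigl(D+\eps(\lambda+\psi)\bigr).
\]
If $D-K-\eps(\lambda+\psi)$ is big, the map defined by $|D|$ is birational onto
its image.
\end{main}

\begin{proof}
We may assume $\eps\le1$. By Proposition~\ref{p:reduce}, it is enough to show,
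for given $0<\eta\le1$, that $15\eta(\lambda+\psi)$ is wide for a full flag for
all large $g$ and all $n$.

Choose $\gamma\ge20/\eta$, and $k$ with $\eta(k^2-1)\ge24$. Then choose $j$ with
$\eta j^2\ge6$, so large that the conclusion of Proposition~\ref{p:third} holds
for $\frac\eta6(\kappa+T_j)$ and $\frac\eta6(\kappa+T_{kj})$ in each genus
$\gamma\le h<2\gamma$. Finally let $g$ be large enough for
Proposition~\ref{p:first}.

The vectors $(k^2,1)$ and $(1,0)$ form a basis of $\zz^2$, and
$(1,1)=(k^2,1)-(k^2-1)(1,0)$. So the parallelogram of
Proposition~\ref{p:first}(a), scaled by $\eta$, covers, and $\eta\lambda$ is
wide for $\mu$. By Propositions~\ref{p:second} and~\ref{p:rules},
$2\eta\lambda$ is wide for $\mu'$. The divisor $\eta(\kappa+S)$ is nef, and
\[
 \eta(\kappa+S)|_{\mu'}\ \ge\ \boxplus_i\tfrac\eta6(\kappa+T_{j_i}).
\]
By Proposition~\ref{p:rules} again, $2\eta\lambda+\eta(\kappa+S)$ is wide for a
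full flag $\nu$ on $\mbar_g$. As $\kappa\le12\lambda$ and $S\le\lambda$, so is
$15\eta\lambda$. This settles the case $n=0$.

For $n>0$ use as a model the $n$-th fiber power of the universal curve. The
center of $\nu$ can be taken to be a very general necklace, which has no
automorphisms. Let $C^1$ be one of its links. The fiber power is smooth over
$\mbar_g$ at the generic point of $(C^1)^n$. So $\nu$ extends to a flag
$\tilde\nu$ with the same value group and with residue field $\cc((C^1)^n)$. The
class $15\eta\lambda$ is wide for $\tilde\nu$, because a big divisor stays big
after subtracting the pullback of a small ample divisor on $\mbar_g$.

The sum $\Omega$ of the $n$ relative dualizing classes is nef, and
$\Omega\le\psi$. It has degree $2\gamma_1\ge1/\eta$ on each factor of $(C^1)^n$.
By all three parts of Proposition~\ref{p:rules}, $15\eta\lambda+\eta\Omega$ is
wide for a full flag.
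\end{proof}

For the line bundles \eqref{e:taut}, write
$I(a;d_i)=\int_{\mbar_{g,n}}\exp(a\lambda+\sum d_i\psi_i)$.

\begin{corollary}\label{c:1}
Let $\eps<1$ and $g\ge g_0(\eps)$. For $a\ge14$ and $d_i\ge2$,
\[
 I(a-13-\eps;\,d_i-1-\eps)\le
 h^0\bigl(\h^a\otimes\textstyle\bigotimes_iL_i^{d_i}\bigr)
 \le I(a+\eps;\,d_i+\eps).
\]
For $a\ge1$ and $d_i\ge1$,
\[
 (-1)^N\chi\bigl(\mbar_{g,n},
 \h^{-a}\otimes\textstyle\bigotimes_iL_i^{-d_i}\bigr)\ge I(a-\eps;\,d_i-\eps).
\]
\end{corollary}

\begin{proof}
The classes in the integrals are nef, and $K\le13\lambda+\psi$. This gives the
first statement. For the second put $G=a\lambda+\sum d_i\psi_i$, which is nef
and big. Kawamata--Viehweg vanishing and Serre duality give
$(-1)^N\chi(-G)=h^0(K+G)$.
\end{proof}

Now let $n=0$, and let $s_g=\inf\{s:\ s\lambda-\delta\text{ is effective}\}$ be
the slope. We use that $s_g$ has order $(\log g)^{-2}$ \cite{BG}, and that
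$V(\kappa)=(2g)!\,e^{O(g)}$ (see \cite{Mi}).

\begin{corollary}\label{c:2}
For all large $g$ the following hold.

\textup{(a)} Let $a\ge14$ and $b\le(a-\frac{27}2)/s_g$ be integers. Then
$|a\lambda-b\delta|$ is birational, and
$h^0(a\lambda-b\delta)\ge48^{-N}V(\kappa)$. In particular, the largest $b$ with
$h^0(14\lambda-b\delta)\ne0$ has order $(\log g)^2$.

\textup{(b)} For every $m\ge2$, the $m$-canonical map of a smooth projective
model of $M_g$ is birational, and the plurigenus $P_m$ satisfies
\[
 (m-1)^N\,V(\kappa)\le P_m\le(2m)^N\,V(\kappa).
\]
\end{corollary}

\begin{proof}
Take $\eps=\frac18$. In (a), with $D=a\lambda-b\delta$, we have
\[
 D-K-\tfrac18\lambda-\tfrac1{48}\kappa\ \ge\
 \bigl(a-\tfrac{27}2\bigr)\lambda-b\delta\ \ge\ 0 .
\]
Conversely, $h^0(D)\neq0$ forces $b\le a/s_g$.

In (b), the $m$-canonical forms on a smooth model are the sections of
$D=m(K-\delta_1)$, by \cite[Theorems 1 and 2]{HM}. For large $g$,
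\[
 D-K-\tfrac18\lambda-(m-1)\kappa\ \ge\
 (m-1)\bigl(\tfrac78\lambda-3\delta\bigr)\ \ge\ 0,
\]
and $D+\frac18\lambda\le2m\kappa$.
\end{proof}

\begin{remark}
The compactness argument in Proposition~\ref{p:third} gives no explicit value of
$g_0$. The lower bound is zero for $D=K$, so the theorem does not decide whether
the geometric genus of $\mbar_g$ is positive.
\end{remark}

\section*{Appendix: From lattice points to sections}
We prove Proposition~\ref{p:reduce}. The method is the familiar lifting of
sections from a divisor by Kawamata--Viehweg vanishing. Related links between
convex bodies and adjoint linear systems appear in \cite{KL,AI}.

For a nonzero rational form $s$ of top degree on $X$, and a prime divisor $E$ on
a smooth model, put $a_E(s)=\ord_E(s)+1$. Let $\nu$ be a full flag, composed of
$\ord_E$ and a flag $\nu'$ on $E$. We regard the values of $\nu'$ as those
values of $\nu$ whose first coordinate is zero. Choose $z$ with $\ord_Ez=1$ and
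define inductively
\[
 \nu(s)=a_E(s)\,\nu(z)+\nu'\bigl(\Res_E(z^{-a_E(s)}s)\bigr),
\]
with $\nu(s)=0$ in dimension zero. This is independent of $z$, and
$\nu(fs)=\nu(f)+\nu(s)$.

Let $d=\dim X$. The same definition applies to a valuation whose value group is
any lattice of rank $d$ in the lexicographically ordered $\qq^d$. Such a
valuation becomes a full flag after an order-preserving change of coordinates,
and we call it a \emph{rational flag}. A \emph{polytope} in
$\cc(X)^*\otimes\qq$ is the set of rational convex combinations of finitely many
elements.

\begin{lemma*}
Let $\nu$ be a full flag, $\Sigma$ a polytope, and $\alpha\in\zz^d$ an interior
point of $\overline{\nu(\Sigma)}$. There is a top form $s$ such that
\begin{enumerate}
\item $\nu(s)=\alpha$;
\item $a_E(s)>\min_\Sigma\ord_E$ for every prime divisor $E$ over $X$;
\item if $\nu^*\ne\nu$ is a rational flag and $\nu^*-\nu$ is equal to a constant
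$c$ on $\Sigma$, then $\nu^*(s)-\nu(s)>c$.
\end{enumerate}
\end{lemma*}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. After multiplying
$\Sigma$ and $s$ by a function, we may assume $\alpha=0$. Let $E$ be the first
divisor of $\nu$. Let $\Sigma_+$ and $\Sigma_0$ be the parts of $\Sigma$ where
$\ord_E\ge0$ and $\ord_E=0$. On a suitable smooth model containing $E$, the
divisor
\[
 P=-\sum_{E'}\bigl(\min_{\Sigma_+}\ord_{E'}\bigr)E'
\]
is the semiample moving part of the system given by the vertices of $\Sigma_+$,
and $E\cup\operatorname{Supp}P$ has simple normal crossings. The coefficient of
$E$ in $P$ is zero. Also $P$ is big, because $\nu(\Sigma_+)$ has dimension $d$.

Apply the induction hypothesis to $\Sigma_0|_E$. By (2), the resulting form $s'$
is a section of $K_E+\lceil P\rceil|_E$. Since $H^1(K_X+\lceil P\rceil)=0$, it
is the residue of a section $s$ of $K_X+E+\lceil P\rceil$. This gives (1). The
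pair $(X,E+\lceil P\rceil-P)$ is purely log terminal, so
\begin{equation}\label{e:plt}
 a_{E^*}(s)>\min_{\Sigma_+}\ord_{E^*}\qquad\text{for all }E^*\ne E
 \text{ over }X .
\end{equation}
Together with $a_E(s)=0>\min_\Sigma\ord_E$, this gives (2).

For (3), let $E^*$ be the first divisor of $\nu^*$. If $E^*\ne E$, then
\eqref{e:plt} says that the first coordinates satisfy
$\nu_1^*(s)>\min_{\Sigma_+}\nu_1^*=c_1$. If $E^*=E$, the valuations induced on
$E$ are different. Otherwise $\nu^*-\nu$ would be $\ord_E$ times a nonzero
vector, which is not constant on $\Sigma$. Their difference is $c$ on
$\Sigma_0|_E$, so (3) for $s'$ gives (3) for $s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:reduce}]
Let $\nu$ be the given flag, and omit it from the notation for bodies. Put
$H=\lambda+\psi$, $R=17/\eps$ and $\Delta_1=\Delta(\frac{\eps^2}{17}H)$, so that
$\Delta(\eps H)=R\Delta_1$. Since $H$ is big, $\Delta_1$ covers. Choose a Borel
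fundamental domain $U\subset\Delta_1$ for $\zz^N$. The body $R\Delta_1$ contains
a translate $U'$ of $U$.

\textbf{Upper bound:} The sections of $D$ give $h^0(D)$ distinct lattice points
of $\Delta(D)$. Adding $U'$ to them gives that many disjoint subsets of
$\Delta(D+\eps H)$, each of volume one.

\textbf{Lower bound:} Let $L$ be an integral divisor on the stack representing
$D-K$. The sections of $D$ are the top forms $s$ for which $\dv s+L$ is
effective on the stack. If $\Sigma\subset\Sigma(L)$, the form given by the Lemma
is such a section. Indeed, in passing from a prime divisor of the coarse space
to the one above it on the stack, both sides of (2) are multiplied by the
ramification index. So the coefficients of $\dv s+L$ are integers greater
than~$-1$.

Let $\Lambda$ be the set of lattice points in the interior of $\Delta(L)$. Each
$\alpha\in\Lambda$ is interior to $\overline{\nu(\Sigma)}$ for some polytope
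$\Sigma\subset\Sigma(L)$. So there is a section $s_\alpha$ of $D$ with
$\nu(s_\alpha)=\alpha$, and $h^0(D)\ge|\Lambda|$.

From now on assume that $L-\eps H$ is big, and let $O$ be the interior of
$\Delta(L-\eps H)$. Then $O+R\Delta_1$ lies in the interior of $\Delta(L)$. The
number of lattice points in $O+u$, averaged over $u\in U'$, is the volume of
$O$. Hence $|\Lambda|\ge V(L-\eps H)$.

\textbf{Birationality:} Fix $o\in O$ and put $W=o+(R-2)\Delta_1$. For $w\in W$,
all lattice points of $w+2\Delta_1$ lie in $\Lambda$. This has two consequences.

First, the differences of points of $\Lambda$ generate $\zz^N$. The lattice
translates of $\Delta_1$ form a locally finite closed cover of the connected
space $\rr^N$. So $\zz^N$ is generated by the lattice vectors $u_1-u_2$ with
$u_1,u_2\in\Delta_1$. For such a vector and suitable $u\in U$, both points
$w+u_i+u$ lie in $\Lambda$.

Second, the convex hull of $\Lambda$ contains a translate of $W$. For $w\in W$
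and $u\in U$ there is a unique $u'\in U$ with $w+u+u'\in\zz^N$, and
$u\mapsto u'$ preserves measure. Averaging over $u$ shows that $w+2\bar u$ lies
in the convex hull, where $\bar u$ is the barycenter of $U$.

Put $t=1/(R-3)\le\eps/14$. Fix one section $s_0$ among the $s_\alpha$, with zero
divisor $D_0$. Since $K\le13H$, the class $L-tD_0=(1-t)L-tK$ is big. Choose
$F\in\Sigma(L-tD_0)$, and let $\Sigma\subset\Sigma(L)$ be the polytope spanned
by the elements $F\cdot(s_\alpha/s_0)^t$. The closure of $\nu(\Sigma)$ contains
a translate of $(1+t)\Delta_1$, so its interior covers.

Let $k'\subset\cc(\mbar_{g,n})$ be the field generated by the ratios of sections
of $D$, and suppose that it is a proper subfield. By the first consequence,
$\nu$ maps $k'^*$ onto $\zz^N$. So the extension is finite, and $\nu$ has
ramification index and residue degree one over $k'$. There is no defect in
residue characteristic zero. Hence $\nu|_{k'}$ has a second extension $\nu^*$,
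a rational flag whose value group contains $\zz^N$.

The difference $\nu^*-\nu$ vanishes on $k'^*$, so it is a constant $c$ on
$\Sigma$. The closures of $\nu(\Sigma)$ and $\nu^*(\Sigma)$ both have interior
points in $\zz^N$. The Lemma, applied to $\nu$ and to $\nu^*$, gives sections
$s$ and $s^*$ of $D$ with
\[
 (\nu^*-\nu)(s)>c>(\nu^*-\nu)(s^*).
\]
This contradicts $s/s^*\in k'$.
\end{proof}

\end{document}
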